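# Kirchhoff's nonlinear plate dynamics as a limit of three-dimensional elastodynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the dynamics of Kirchhoff's geometrically nonlinear plate from three-dimensional nonlinear elastodynamics. The plate is a closed band with free edges, and its displacements and rotations are of order one. We prove that the limit problem, an evolution of isometric immersions, has a unique smooth local solution for all smooth data with nonvanishing curvature. If the rulings stay within 44° of the width direction, this motion is approximated at rate $h^{1/2}$ by classical three-dimensional solutions, on every compact part of its lifespan. The existence of these solutions is part of the theorem. No viscosity, smallness of the data, or growth condition on the stored energy is assumed.

## 1. Introduction

### 1.1 Previous results

Friesecke, James and Müller derived Kirchhoff's nonlinear bending energy [FJM1], and then a hierarchy of static plate theories [FJM2]. For a plate of thickness $h$, loads of order $h^3$ give von Kármán's theory, with deflections of order $h$. Loads of order $h^2$ give Kirchhoff's theory, with deflections of order one.

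In dynamics, only the small-deflection part of this hierarchy has been justified.

* Abels, Mora and Müller [AMM1] showed that weak solutions satisfying the energy inequality, if they exist, converge to solutions of the dynamic von Kármán equations.
* In [AMM2] they constructed strong solutions for laterally periodic plates with well-prepared data. In the von Kármán regime the data must be small.
* There are analogues for shells [QY], linear beams [AA], von Kármán rods [CS] and atomistic plates [BS]. In all of them the deformation stays close to a rigid one.

For *rods* with large rotations, convergence is known for equilibria [MM] and for regularized viscoelastic evolutions without inertia [NR]. Truncated dynamic models of inextensible plates are derived formally in [DMWD]. To my knowledge, no large-rotation plate dynamics has been derived from three-dimensional elastodynamics, and no existence theorem is available for the limit problem below.

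### 1.2 Results

Let $\mathbb T=\mathbb R/L\mathbb Z$ and $S=\mathbb T\times[0,1]$. Let $\Sigma_h$ be the rectangle $(0,1)\times(-\frac h2,\frac h2)$ with its corners rounded off, within distance $h/4$, by a fixed smooth convex profile scaled by $h$. The plate is $\Omega_h=\mathbb T\times\Sigma_h$, a flat strip whose ends are glued.

Near $SO(3)$ the stored energy is $W(F)=\hat W(\frac12(F^TF-I))$. Here $\hat W$ is smooth, $\hat W(0)=0$, $\hat W'(0)=0$, and $\mathbb C=\hat W''(0)$ is isotropic, with Young's modulus $E>0$ and Poisson's ratio $\nu\in(-1,\frac12)$. We pad $2\times2$ matrices and 2-vectors with zeros, and $G''$ denotes the upper $2\times 2$ block of a matrix $G$. Put
$$D=\frac{E}{12(1-\nu^2)},\qquad \nu'=\frac{\nu}{1-\nu},\qquad \mathbb C_2B=12D\big((1-\nu)B+\nu(\operatorname{tr}B)I_2\big).$$
Then
$$\mathbb C(B-\nu'\operatorname{tr}B\;e_3\otimes e_3)=\mathbb C_2B,\qquad \mathbb C\operatorname{diag}(1,-\nu,-\nu)=E\,e_1\otimes e_1. \tag{1}$$

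Given a smooth force $f(t,x_1,x_2)$, we study
$$z_{tt}=h^{-2}\operatorname{div}W'(\nabla z)+f\ \text{ in }\Omega_h,\qquad W'(\nabla z)\,\mathsf n=0\ \text{ on }\partial\Omega_h. \tag{2}$$
This is the equation of [AMM1] with load $h^2f$ and physical time $t/h$.

For a smooth isometric immersion $y:S\to\mathbb R^3$, let $n=\partial_1y\times\partial_2y$, $R=(\partial_1y,\partial_2y,n)$ and $A=\nabla y^T\nabla n$. We call $y$ a **regular band** if $A_{11}$ vanishes nowhere. Its rulings then have direction $(\theta,1)$, where $\theta=-A_{12}/A_{11}$. An *infinitesimal bending* of $y$ is a field $u$ with $\epsilon_y(u):=\operatorname{sym}(\nabla y^T\nabla u)=0$.

A **Kirchhoff motion** is a smooth path $y(t)$ of regular bands such that
$$\mathcal F_y(\phi):=\int_S (y_{tt}-f)\cdot\phi+D\,\nabla^2y:\nabla^2\phi=0\quad\text{for all infinitesimal bendings $\phi$ of $y(t)$.} \tag{3}$$
This is Hamilton's principle for the bending energy $\frac D2\int_S|A|^2$ of [FJM1].

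**Theorem 1.** For every regular band $y_0$ and every smooth infinitesimal bending $y_1$ of $y_0$, there is a unique Kirchhoff motion near $t=0$ with $y(0)=y_0$ and $y_t(0)=y_1$.

**Theorem 2.** Let $y$ be a Kirchhoff motion on a neighbourhood of $[0,T]$ with
$$\theta^2<\frac{1-\nu e^{-\pi}}{1+e^{-\pi}}. \tag{4}$$
(For every $\nu$, this holds if $|\theta|\le\tan44^\circ$.) Then for all small $h$, problem (2) has a solution $z^h\in C^\infty([0,T]\times\overline\Omega_h)$ with
$$|z^h-y|+|z^h_t-y_t|+|\nabla z^h-R|\le Ch^{1/2},\qquad \operatorname{dist}(\nabla z^h,SO(3))\le Ch,$$
$$\sup_t\ \frac1h\int_{\Omega_h}\Big|\frac1hR^TW'(\nabla z^h)-\frac{x_3}h\,\mathbb C_2A\Big|^2\le Ch^{1/2}.$$
Moreover, there is $m_0$ such that the same conclusions hold for all smooth compatible Cauchy data within distance $h^{m_0}$ of those of $z^h$ in $H^4\times H^3$.

Regular bands depend on two functions of one variable, and their rulings move through the material. The motions are therefore not restricted to cylindrical bending, as they would be for a doubly periodic plate.

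Like [AMM2], Theorem 2 concerns prepared data. I make no claim about arbitrary weak solutions of bounded energy, or about surfaces with flat points. I do not know whether (4) can be removed.

### 1.3 Method and quoted results

The limiting bending moment does not vanish at a free edge. This produces a layer of width $\sqrt h$, found formally by Lamb [La] and by Fung and Wittrick [FW], in which the scaled membrane force is of order $1/h$. Sections 4 and 5 correct this layer to arbitrary order.

Section 6 proves stability uniformly in $h$, using two observations. First, the singular membrane force enters the second variation as a bounded multiple of a Hessian determinant, so it only changes the effective Poisson ratio. A related use of determinants appears for ribbons in [FHMP]. Second, the stiff part of the linearized operator, which turns with the rulings, can be frozen by a multiplier adapted to them.

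Besides Korn's inequality and elliptic regularity, we quote two theorems.

* **Nash–Moser** [H, II.3.1.1 and III.1.1.1]. A smooth tame map between tame Fréchet spaces has a smooth local inverse if its derivatives have a continuous tame family of inverses.
* **Local existence** [K]; see also [AA]. For fixed $h$ and smooth compatible data, forces and tractions, (2) has a unique smooth local solution, provided $W''(\nabla z)$ satisfies Gårding's inequality on $H^1$. The solution continues while $\nabla z$ stays in a compact part of a region where this holds and $\int\|\nabla_{t,x}^2z\|_\infty\,dt<\infty$. This applies here because $\Omega_h$ is diffeomorphic to a solid torus and [K] allows variable coefficients.

## 2. The limit problem

### 2.1 Geometry

For a regular band, Gauss's equation gives $A_{22}=\theta^2A_{11}$, and Codazzi's equations give $\partial_2\theta+\theta\partial_1\theta=0$. Hence $S$ is foliated by the segments $(x_1,x_2)=(s+r\theta(s),r)$, on which $R$ is constant. The Jacobian is $J=1+r\theta'>0$, and
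$$y=c(s)+r\,d(s),\qquad c''=-\kappa n,\quad \kappa\ne0,\qquad d'=\theta'c'.$$
Thus $y$ is the rectifying developable of its edge $c$ (cf. [W]). Conversely, every closed unit-speed curve $C^4$-close to $c$ is the edge of a unique nearby regular band.

For $u:S\to\mathbb R^3$ introduce the components
$$\mathsf u_1=u\cdot d,\qquad \mathsf u_2=u\cdot c'/J,\qquad \mathsf u_3=-u\cdot\partial_s(c'/J).$$
They determine $u$ because $\kappa\neq0$. In the coordinates $(s,r)$, the strain $\epsilon=\epsilon_y(u)$ satisfies
$$\partial_r\mathsf u_1=\epsilon_{rr},\qquad \partial_r\mathsf u_2+J^{-2}\partial_s\mathsf u_1=2J^{-2}\epsilon_{rs},\qquad \partial_s\mathsf u_2+\mathsf u_3=J^{-2}\epsilon_{ss}. \tag{5}$$
This triangular system has three consequences.

**(G1)** The problem $\epsilon_y(u)=\gamma$, $\nabla y^Tu|_{r=0}=\zeta$ has a unique solution $u=\mathcal S\gamma+\mathcal J\zeta$. The operators $\mathcal S$ and $\mathcal J$ are built from smooth multiplications, $\partial_s$ and $\int_0^r$.

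**(G2)** In $\mathsf u_1$ and $\mathsf u_2$, the strain is always integrated in $r$. Transposing, every $g:S\to\mathbb R^2$ can be represented as
$$\int_Sg\cdot\nabla y^Tu=\int_SN:\epsilon_y(u)+\int_{\mathbb T}\lambda\cdot\nabla y^Tu|_{r=0}.$$
Here $N$ has one more $r$-derivative than $g$, at the cost of finitely many $s$-derivatives.

**(G3)** Infinitesimal bendings are affine in $r$. With $\alpha_i=\mathsf u_i|_{r=0}$, they are given by
$$u\cdot d=\alpha_1,\qquad u\cdot c'=\alpha_2+r(\theta'\alpha_2-\alpha_1'),\qquad \kappa\,u\cdot n=-\partial_s(u\cdot c').$$
Put $\xi=((1+\partial_s)^2\alpha_1,(1+\partial_s)\alpha_2)$. The map $\xi\mapsto u$ has order zero in $s$, and $\|u\|_{H^j(S)}\simeq\|\xi\|_{H^j(\mathbb T)}$.

We also need a chart. Given small $\zeta$, let $v=\mathcal J\zeta|_{r=0}$, so that $v'\cdot c'=0$. Take the unit-speed curve that has the same mean as $c+v$ and whose tangent is parallel to
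$$c'+v'+(I-c'\otimes c')\mathbf a .$$
The matrix $\int(I-c'\otimes c')$ is invertible. So closedness determines $\mathbf a\in\mathbb R^3$, and $\mathbf a=O(\|v'\|_\infty^2)$. Call the corresponding band $\Xi_y(\zeta)$. To invert this map, divide the new tangent by its $c'$-component and integrate. Thus $\Xi_y$ is a smooth tame chart, and $\Xi_y(\zeta)=y+\mathcal J\zeta+O(\zeta^2)$.

### 2.2 Proof of Theorem 1

Define $P(y)$, a function of $(t,s)$, by $\int_{\mathbb T}P(y)\cdot\zeta=\mathcal F_y(\mathcal J\zeta)$. Then (3) reads $P(y)=0$. Call a function *flat* if it vanishes to infinite order at the initial time. Write $|\cdot|_k$ for the $C^k$ norm.

**Lemma 1.** Let $y$ be any smooth path of regular bands on a compact interval. For each flat $g$ there is a unique flat $\zeta$ with $P'(y)\mathcal J\zeta=g$. For a fixed $k_0$, locally uniformly in $y\in C^{k_0}$,
$$|\zeta|_k\le C_k\big(|g|_{k+k_0}+|y|_{k+k_0}|g|_0\big).$$

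*Proof.* Differentiate the two conditions in (G1) that define the test field $\phi$. This shows that the derivative of $\mathcal F_y(\phi)$ in the direction $u$ is
$$\int_S\big(u_{tt}\cdot\phi+D\nabla^2u:\nabla^2\phi\big)-\mathcal F_y\Big(\mathcal S\operatorname{sym}(\nabla u^T\nabla\phi)+\mathcal J(\nabla u^T\phi|_{r=0})\Big).$$
In the last term, integrate by parts all $s$-derivatives that fall on the products. By (G3), what remains has order at most one in each argument.

The time derivative at fixed $x$ differs from that at fixed $(s,r)$ by a scalar multiple of $\partial_s$. Hence, in the variable $\xi$, the equation is
$$\mathsf M\xi_{tt}+\mathsf G\xi_t+\mathsf K\xi+\mathsf L\xi=\tilde g,$$
where:

* $\mathsf M$ is symmetric, positive definite and of order 0;
* $\mathsf G$ has order 1, and $\mathsf G+\mathsf G^*$ has order 0;
* $\mathsf K$ is symmetric of order 4, and $\mathsf K+1$ is coercive on $H^2$;
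* $\mathsf L$ has order 2.

Taking $i$ time derivatives or commutators with $\partial_s$ preserves these orders, with norms at most $C(1+|y|_{i+k_0})$.

Apply $\partial_t^j$ and test with $\partial_t^{j+1}\xi$. Integrate by parts in time the terms containing derivatives of $\mathsf K$. Gronwall's inequality then bounds $X_j=\sup_t(\|\partial_t^{j+1}\xi\|_{L^2}+\|\partial_t^j\xi\|_{H^2})$. This gives uniqueness and, by Galerkin approximation, existence.

Next apply $\|\eta\|_{H^2}\lesssim\|\mathsf K\eta\|_{H^{-2}}+\|\eta\|_{L^2}$ to $\eta=\partial_t^j\partial_s^l\xi$ with $l\ge1$. For $Y_k=X_k+\sum_{j+l\le k}\sup_t\|\partial_t^j\partial_s^l\xi\|_{H^2}$, the two estimates give
$$Y_k\le C_k\Big(|\tilde g|_k+\sum_{i=1}^k(1+|y|_{i+k_0})Y_{k-i}\Big).$$
Induction, interpolation of the $C^k$ norms and Sobolev embedding finish the proof. ∎

In the chart $\Xi_{y_0}$, the coefficient of the second time derivative in $P$ is invertible at $t=0$. So the data determine a unique formal Taylor series. By Borel's lemma there is a path $y_*$ with these data and with $P(y_*)$ flat.

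Flat functions form a tame space: by Seeley extension, they are a direct summand of the smooth functions on a longer interval. By Lemma 1, the Nash–Moser theorem applies to $\mathbf P(\zeta)=P(\Xi_{y_*}(\zeta))$ on this space. For small $\delta$, the image of $\mathbf P$ therefore contains the delayed function $\mathbf P(0)(\cdot-\delta)$, which vanishes on $[0,\delta]$. This device is Hamilton's. It gives a solution on $[0,\delta]$. The same argument backwards in time gives a solution with the same Taylor series.

For uniqueness, let $y_*$ and $\Xi_{y_*}(\zeta)$ both be solutions, so that $\zeta$ is flat. Cut $\zeta$ off between $\delta$ and $2\delta$. For small $\delta$ the result lies where $\mathbf P$ is invertible, and its image $g$ vanishes on $[0,\delta]$. Linear uniqueness gives $\frac d{d\lambda}\mathbf P^{-1}(\lambda g)=0$ on $[0,\delta]$. Hence $\zeta=0$ there. ∎

## 3. Calculus on the thin domain

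### 3.1 Korn inequalities

Until Section 7, all integrals over $\Omega_h$ or $\Sigma_h$ in norms $\|\cdot\|$ and products $\langle\cdot,\cdot\rangle$ carry the factor $1/h$. A bar denotes the average over $|x_3|<h/4$. Greek indices take the values 1 and 2.

Let $\varpi(\eta)=\frac12(\frac14-\eta^2)$. Fix a mollifier $\varrho\ge0$ on the unit disc and a number $\ell\ge1$. Define
$$\mathsf mg(x_1,x_2)=\int_{|\eta_3|<1/2}12\varpi(\eta_3)\varrho(\eta_1,\eta_2)\,g\big(x_1+\ell h\eta_1,\ 2\ell h+(1-4\ell h)x_2+\ell h\eta_2,\ h\eta_3\big)\,d\eta .$$
This operator commutes with $\partial_\alpha$ up to constant factors $1+O(h)$. It satisfies
$$\|\mathsf mg\|+h\|\mathsf m\nabla g\|\lesssim\|g\|,\qquad \|g-\mathsf mg\|\lesssim h\|\nabla g\|,\qquad \|\mathsf m\partial_\alpha g\|\le \frac{C_0}{\ell h}\|g\|. \tag{6}$$
Constants written $C_0$ are independent of $\ell$.

**Lemma 2** (cf. [GH]). Suppose $|\nabla Q|\lesssim1$ and $|Q^TQ-I|\lesssim h$. Let $\mathsf e=\operatorname{sym}(Q^T\nabla w)$ and $X=\mathsf m\nabla w$. For $h\le\delta\le1$,
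$$\|\nabla w-X\|+h\|\nabla X\|\lesssim\|\mathsf e\|+h\|w\|,\qquad \|\nabla w\|\lesssim\frac\delta h\|\mathsf e\|+\frac1\delta\|w\|.$$

*Proof.* On a cell of size comparable to $h$, the field $Q$ is a constant orthogonal matrix up to $O(h)$. Korn's inequality on overlapping cells bounds the first left side by a multiple of $k=\|\mathsf e\|+h\|\nabla w\|$. Since $|\partial_3w|\lesssim|\mathsf e|+|\partial_1w|+|\partial_2w|$, interpolation on $S$ gives
$$\|\nabla w\|\lesssim k+\|\nabla\mathsf mw\|\lesssim \delta k/h+\|w\|/\delta.$$
For small $\delta$, absorb the term $\delta\|\nabla w\|$. Both claims follow. ∎

Write $\nabla_\perp\phi=(0,\partial_2\phi,\partial_3\phi)$. Let $V$ be $H^1(\Sigma_h;\mathbb R^3)$ with the norm $\|\phi\|_V=\|\operatorname{sym}\nabla_\perp\phi\|+\|\phi\|$. Applied to fields independent of $x_1$, Lemma 2 gives, for every $\varepsilon>0$ and small $h$,
$$h^{1/2}\|\nabla_\perp\phi\|\le\varepsilon\|\phi\|_V+C_\varepsilon\|\phi\|,\qquad \|\nabla_\perp\phi-\overline{\nabla_\perp\phi}\|+h^{-1/2}\|\phi-\bar\phi\|\lesssim\|\phi\|_V. \tag{7}$$

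### 3.2 Orders of magnitude

Let $\mathsf X$ be a space of functions of the cross-sectional variables. A family is *$O(h^a)$ in $\mathsf X$* if it is smooth in $(t,x_1)$ with values in $\mathsf X$, and each derivative $\partial_t^i\partial_1^j$ is uniformly $O(h^a)$ as $h\to0$. We use four classes.

* $u\in\mathcal L^a$ if every $(h\nabla)^ku$ is $O(h^a)$ in $L^2(\Sigma_h)$.
* $u\in\mathcal B^a$ if the same holds in $L^\infty(\Sigma_h)$.
* $q\in\mathcal V^a$ if $q\in\mathcal L^a$ and $\operatorname{sym}\nabla q\in\mathcal L^a$.
* $\mathcal R^a$ consists of the functionals that are $O(h^a)$ in $V'$. They act on fields on $\Omega_h$ by integration in $x_1$.

Sobolev's inequality on cells gives $\mathcal L^a\subset\mathcal B^{a-1/2}$. If $u\in\mathcal L^a$ and $\nabla u\in\mathcal L^{a-1/2}$, then $u\in\mathcal B^{a-1/4}$; apply the one-dimensional Agmon inequality to $\bar u$. Since $\nabla^2q$ is a linear expression in $\nabla\operatorname{sym}\nabla q$, (7) shows that
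$$q\in\mathcal V^a\ \Longrightarrow\ q\in\mathcal B^{a-1/4},\quad \nabla q\in\mathcal L^{a-1/2}\cap\mathcal B^{a-3/4},\quad\nabla^2q\in\mathcal L^{a-1}. \tag{8}$$

In these classes, $x_1$-derivatives on test functions cost nothing. To make this precise, write $\|\mathsf T\phi\|_{\mathsf Y}\preceq h^a\|\phi\|_{\mathsf X}$ if $\mathsf T$ and each of its time derivatives has norm $O(h^a)$ from $H^{k+m}(\mathbb T;\mathsf X)$ to $H^k(\mathbb T;\mathsf Y)$, for some $m$ and all $k\in\mathbb Z$. By transposition, composing with $\mathsf T$ turns a functional that is $O(h^b)$ in $\mathsf Y'$ into one that is $O(h^{a+b})$ in $\mathsf X'$. The change of variables $x_1\leftrightarrow s$ and the operator $\mathcal S$ are bounded in this sense on every $H^j(0,1)$.

By (7), we have the following rule.

**(R)** The functional $\langle H,\nabla\phi\rangle+\langle g,\phi\rangle$ lies in $\mathcal R^a$ if $g\in\mathcal L^a$ and $H$ is a sum of a symmetric field in $\mathcal L^a$, a field in $\mathcal L^a$ that is odd in $x_3$, and a field in $\mathcal L^{a+1/2}$.

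## 4. The first approximation

Fix $y$ as in Theorem 2. We work on an interval $[t_0,T]$ with $t_0<0$.

### 4.1 States and residuals

A *state* is a pair $(\tilde y,q)$, where $\tilde y$ is a path of regular bands with frame $\tilde R$ and curvature $\tilde A$. It represents the deformation
$$z=\tilde y+\tilde R(x_3e_3+hq).$$
Put $\tilde\nabla\phi=\tilde R^T\nabla(\tilde R\phi)=\nabla\phi+\phi_3\tilde A-e_3\otimes\tilde A\phi$, and
$$F=\tilde R^T\nabla z=I+x_3\tilde A+h\tilde\nabla q,\qquad \sigma=\tfrac1h\hat W'\big(\tfrac12(F^TF-I)\big),\qquad \mathsf e(\phi)=\operatorname{sym}(F^T\tilde\nabla\phi).$$
The weak form of (2) is $\mathcal E(z)=0$, where
$$\mathcal E(z)[\psi]=\langle z_{tt}-f,\psi\rangle+h^{-1}\langle\sigma,\nabla z^T\nabla\psi\rangle.$$

The *fast residual* is
$$\rho[\phi]=h\,\mathcal E(z)[\tilde R\phi]=h\langle z_{tt}-f,\tilde R\phi\rangle+\langle\sigma,\mathsf e(\phi)\rangle.$$

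Next, vary $\tilde y$ by the bending $u=\mathcal J\zeta$, keeping $q$ fixed. Let $\psi_\zeta$ be the resulting variation of $z$. The variation of $\tilde A$ is $B=-\tilde n\cdot\nabla^2u$. The *slow residual* is
$$\mathsf s[\zeta]=\mathcal E(z)[\psi_\zeta]=\langle z_{tt}-f,\psi_\zeta\rangle+\big\langle F\sigma,(\tfrac{x_3}h+q_3)B-e_3\otimes Bq\big\rangle .$$
We regard $\mathsf s$ as a function of $(t,s)$.

Since $B_{rr}=0$, we have $\operatorname{cof}\tilde A:B=0$. Therefore $\frac1{12}\mathbb C_2\tilde A:B=D\,\nabla^2\tilde y:\nabla^2u$. It follows that $\mathsf s-P(\tilde y)$ is a sum of integrals, each of which either extends over the removed corners or contains one of the factors
$$z-\tilde y,\quad (z-\tilde y)_{tt},\quad q,\quad F-I,\quad \sigma-\tfrac{x_3}h\mathbb C_2\tilde A. \tag{9}$$

### 4.2 The edge layer

Let $\Gamma(\eta)=e^{-\eta}(\cos\eta+\sin\eta)$. Then $\Gamma''''=-4\Gamma$, $\Gamma(0)=1$ and $\Gamma'(0)=0$, and $0\le1-\Gamma\le1+e^{-\pi}$ on $[0,\infty)$. With $\mathsf k=(EA_{11}^2/4D)^{1/4}$, define
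$$\Phi_0=D(\nu+\theta^2)\Big[1-\Gamma\Big(\frac{\mathsf kx_2}{\sqrt h}\Big)-\Gamma\Big(\frac{\mathsf k(1-x_2)}{\sqrt h}\Big)\Big],$$
$$\beta=\frac{h\,\partial_2^2\Phi_0}{EA_{11}},\qquad b=A_{11}\Big(\frac{\Phi_0}D-\nu-\theta^2\Big),\qquad \hat A=A+b\,e_2\otimes e_2.$$
The choice of $\mathsf k$ gives $b+h\partial_2^2\beta\in\mathcal B^{1/2}$. Also $(\mathbb C_2\hat A)_{22}=12A_{11}\Phi_0$. Set
$$v_3=-\nu A_{11}\beta-\tfrac h2(\partial_2\beta)^2,\qquad v_1=-2\int_0^{x_2}A_{12}\beta,\qquad v_2=\int_0^{x_2}(v_3-A_{22}\beta),$$
$$q^0=(v_1,v_2,\beta)+x_3(-\partial_1\beta,-\partial_2\beta,v_3)-\nu'\frac{x_3^2}{2h}\operatorname{tr}\hat A\;e_3 .$$
Note that $v_1,v_2\in\mathcal B^{1/2}$. For the state $(y,q^0)$, substitution gives
$$F=I+h\partial_2\beta\,(e_3\otimes e_2-e_2\otimes e_3)+\mathcal B^1,$$
$$\frac{F^TF-I}{2h}=\frac{x_3}h\big(\hat A-\nu'\operatorname{tr}\hat A\;e_3\otimes e_3\big)+A_{11}\beta\operatorname{diag}(1,-\nu,-\nu)+\mathcal B^{1/2}.$$
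By (1), its stress is $\frac{x_3}h\mathbb C_2\hat A+h\partial_2^2\Phi_0\,e_1\otimes e_1+\mathcal B^{1/2}$. All the factors (9) are therefore $O(h^{1/2})$ in $L^1$. Since $P(y)=0$, this state has $\mathsf s=O(h^{1/2})$.

Let $\chi(x_2)\in[0,1]$ be a cutoff on the scale $h$, equal to 0 within distance $h$ of the edges and to 1 beyond distance $2h$. Put $\Phi=\chi\Phi_0$ and $M=\chi\,\mathbb C_2\hat A$. Because $1-\Gamma$ vanishes to second order at 0,
$$M,\ \Phi,\ h^{1/2}\nabla\Phi,\ h\nabla^2\Phi\in\mathcal B^0,\qquad h\nabla M\in\mathcal L^{1/2},\qquad M_{22}=12A_{11}\Phi. \tag{10}$$

A state is **admissible** if $\tilde y-y=O(h^{1/2})$ in every $C^k$ and $q-q^0\in\mathcal V^{1/2}$. The formulas above and (8) show that every admissible state satisfies
$$q\in\mathcal B^0\cap\mathcal L^{1/4},\quad F-I\in\mathcal B^{1/2}\cap\mathcal L^{3/4},\quad (F-I)e_1\in\mathcal B^1,\quad \nabla F,\ \sigma\in\mathcal B^0, \tag{11}$$
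$$\sigma=\tfrac{x_3}hM+h\partial_2^2\Phi\,e_1\otimes e_1+\mathcal L^{1/2},\qquad \sigma-\tfrac{x_3}h\mathbb C_2\tilde A\in\mathcal L^{1/4}. \tag{12}$$
An admissible state has **order $a$** if $\rho\in\mathcal R^a$ and $\mathsf s=O(h^a)$.

### 4.3 Three lemmas on admissible states

**Lemma 3 (an almost equilibrated stress).** Let
$$\sigma^1=\tfrac{x_3}hM+h\operatorname{cof}\nabla^2\Phi+2h\,\varpi(\tfrac{x_3}h)\operatorname{sym}(\operatorname{div}M\otimes e_3).$$
Then $\sigma-\sigma^1\in\mathcal L^{1/2}$, and
$$\langle\sigma^1,\mathsf e(\phi)\rangle=\langle H^o,\nabla\phi\rangle+\rho^1[\phi],$$
where $H^o\in\mathcal L^{1/2}$ is odd in $x_3$ and $\rho^1$ is $O(h)$ in $H^1(\Sigma_h)'$. Moreover $\rho\in\mathcal R^{1/2}$, and
$$\rho[\phi]=\langle H,\nabla\phi\rangle+\langle g,\phi\rangle\quad\text{with }H\in\mathcal L^{1/2},\ g\in\mathcal L^0. \tag{13}$$

*Proof.* The first claim follows from (10) and (12). The field $\sigma^1$ is traction free, and the first two components of its divergence vanish. Hence $\langle\sigma^1,\tilde\nabla\phi\rangle=h\langle g^1,\phi\rangle$, where
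$$g^1=(\tilde A:\operatorname{cof}\nabla^2\Phi-\varpi\operatorname{div}\operatorname{div}M)\,e_3-\varpi\tilde A\operatorname{div}M,\qquad hg^1\in\mathcal L^0.$$
Replacing $\phi$ by $\bar\phi$ costs $O(h)\|\nabla\phi\|$. After that, $\varpi$ may be replaced by its mean $\frac1{12}$. The terms with two $x_2$-derivatives are then
$$\tilde A_{11}\partial_2^2\Phi-\partial_2^2(A_{11}\Phi)=\partial_2\big[(\tilde A_{11}-A_{11})\partial_2\Phi-\Phi\,\partial_2(\tilde A_{11}+A_{11})\big]+\Phi\,\partial_2^2\tilde A_{11}.$$
The bracket is bounded. So every term is at worst $\partial_2$ of a bounded function vanishing near the edges, and $h\langle g^1,\cdot\rangle$ is $O(h)$ in $(H^1)'$.

By (11), $(F-I)\sigma^1=H^o+\mathcal L^1$ with $H^o=\frac{x_3}h(\bar F-I)M$. In the zero-order terms of $\langle H^o,\tilde\nabla\phi\rangle$, oddness lets us replace $\phi$ by $\phi-\bar\phi$. This proves the decomposition and (13). Finally, $\rho\in\mathcal R^{1/2}$ by (7) and (R). ∎

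In particular, $(y,q^0)$ has order $\frac12$.

**Lemma 4 (lifting).** There is a linear operator $\mathcal P$, acting on symmetric $3\times3$ fields $\gamma(x_1,x_2)$, such that
$$h^{-1/2}\|\mathsf e(\mathcal P\gamma)-\gamma\|+\|\mathcal P\gamma\|_{H^1}+h^{1/2}\|\nabla^2\mathcal P\gamma\|\preceq\|\gamma\|_{H^1(0,1)}.$$
If $\gamma$ is $O(h^a)$ in $H^1(0,1)$, then $\mathcal P\gamma\in\mathcal V^a$.

*Proof.* Reflect $\gamma$ and mollify it in $x_2$ on the scale $h^{1/2}$. The result $\hat\gamma$ satisfies $\|\hat\gamma-\gamma\|\lesssim h^{1/2}\|\gamma\|_{H^1}$, and $\|\hat\gamma\|_{H^j}\lesssim h^{(1-j)/2}\|\gamma\|_{H^1}$ for $j\ge1$. With $\mathcal S$ taken at $\tilde y$, let $\mathcal P\gamma=u+x_3v$, where
$$u=\tilde R^T\mathcal S\hat\gamma'',\qquad v_\alpha=2\hat\gamma_{\alpha3}-\partial_\alpha u_3+(\tilde Au)_\alpha,\qquad v_3=\hat\gamma_{33}.$$
Then $\operatorname{sym}\tilde\nabla\mathcal P\gamma=\hat\gamma+x_3\operatorname{sym}\tilde\nabla v$. Since $F-I\in\mathcal B^{1/2}$, all claims follow. ∎

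**Lemma 5.** Let $N$ be a symmetric $2\times2$ field that is $O(h^a)$ in $H^1(0,1)$. Let $m$ be a bounded function of $x_3/h$. Then $\langle mN,\mathsf e(\phi)-\tilde\nabla\phi\rangle\in\mathcal R^{a+1/4}$. If $\int_{-1/2}^{1/2}m=0$, then also $\langle mN,\tilde\nabla\phi\rangle\in\mathcal R^{a+1/4}$.

*Proof.* The first claim follows from $|N|\lesssim h^a$, $F-I\in\mathcal L^{3/4}$ and (7).

For the second, cut $N$ off within distance $h^{1/2}$ of the edges. The removed part has $L^2$ norm $O(h^{a+1/4})$. The remaining part has gradient $O(h^{a-1/4})$ in $L^2$. In that part, integrate by parts and replace $\phi$ by $\phi-\bar\phi$. By (7), this gains $h^{1/2}$. ∎

## 5. Approximate solutions of arbitrary order

**Proposition 6.** For every $a$ there is a state of order $a$ on some interval $[t_0,T]$ with $t_0<0$.

*Proof.* Suppose a state has order $a_*\ge\frac12$, and put $a=\max(\frac12,a_*-\frac18)$. We construct a state of order $a+\frac14\ge a_*+\frac18$.

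**Step 1: a problem on each cross-section.** Write $\phi'=(\phi_1,\phi_2,0)$ and $\mathcal T\phi=\phi-x_3\partial_1\phi_3\,e_1$. Then $\|\mathcal T^{\pm1}\phi\|_V\preceq\|\phi\|_V$. Define
$$\mathsf e^0(\phi)=\operatorname{sym}(F^T\nabla_\perp\phi)+\phi_3\tilde A,\qquad \mathsf e^1(\phi)=\operatorname{sym}(\partial_1\bar\phi'\otimes e_1-e_3\otimes\tilde A\bar\phi').$$
The substitution $\mathcal T$ cancels the shear $\partial_1\phi_3$. So (7) and (11) give
$$\|\mathsf e(\mathcal T\phi)-\mathsf e^0(\phi)-\mathsf e^1(\phi)\|\preceq h^{1/2}\|\phi\|_V,\qquad \|\mathsf e^1(\phi)\|_{H^1(0,1)}\preceq\|\phi\|_V. \tag{14}$$

The form $\mathfrak b(q,\phi)=\langle\mathbb C\mathsf e^0(q),\mathsf e^0(\phi)\rangle+\langle q',\phi'\rangle$ is uniformly coercive on $V$. Indeed, $\mathsf e^0_{11}(\phi)=\tilde A_{11}\phi_3$, so $\mathfrak b$ controls $\|\phi\|$. The term $(F-I)^T\nabla_\perp\phi$ is then absorbed using (7).

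For each $(t,x_1)$, solve
$$\mathfrak b(q^1,\phi)=-\rho[\mathcal T\phi].$$
The $(t,x_1)$-derivatives of $\mathfrak b$ are bounded on $V$. Hence $q^1$ is $O(h^{a_*})$ in $V$.

We claim that $q^1\in\mathcal V^a$. Let $\|\cdot\|_k$ be the $L^2$ norm with up to $k$ derivatives $h\nabla_\perp$. Regard the equation as the constant-coefficient traction problem for $\mathbb C$, with right side given by (13) and by the terms involving $F-I$, $\tilde A$ and $q^1$. Apply local elliptic estimates on cells of size $h$, after subtracting infinitesimal rigid motions. Since $\|\nabla_\perp q^1\|_k\lesssim\|\nabla_\perp q^1\|+\|\operatorname{sym}\nabla_\perp q^1\|_k$, we obtain
$$\|\operatorname{sym}\nabla_\perp q^1\|_k\lesssim\|q^1\|_V+h^{1/2}+h^{1/2}\|\operatorname{sym}\nabla_\perp q^1\|_k .$$
So this norm is $O(h^{1/2})$ for every $k$, and $O(h^{a_*})$ for $k=0$. The same holds inductively for all $(t,x_1)$-derivatives. Interpolation in $k$ proves the claim.

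**Step 2: the membrane correction.** Use (14), integrate by parts in $x_1$, and replace $\phi$ by $\mathcal T^{-1}\phi$. Modulo $\mathcal R^{a+1/2}$, this gives
$$\rho[\phi]+\langle\mathbb C\mathsf e(\mathcal Tq^1),\mathsf e(\phi)\rangle\equiv\langle\mathbb C\mathsf e^1(q^1),\mathsf e(\phi)\rangle+\int_Sg\cdot\bar\phi',$$
where $g$ is $O(h^a)$ in $L^2(0,1)$. Apply (G2) with $u=\tilde R\bar\phi$, and then Lemma 5 with $m=1-2\cdot\mathbf 1_{(-1/4,1/4)}$. Modulo $\mathcal R^{a+1/4}$,
$$\int_Sg\cdot\bar\phi'\equiv\langle N,\mathsf e(\phi)\rangle+\int_{\mathbb T}\lambda\cdot\bar\phi'|_{x_2=0}.$$
Here $N$ is $O(h^a)$ in $H^1(0,1)$ and $\lambda=O(h^a)$. By Lemma 4, the field
$$\hat q=\mathcal Tq^1-\mathcal P\big(\mathsf e^1(q^1)+\mathbb C^{-1}N\big)\in\mathcal V^a$$
satisfies
$$\rho[\phi]+\langle\mathbb C\mathsf e(\hat q),\mathsf e(\phi)\rangle\equiv\int_{\mathbb T}\lambda\cdot\bar\phi'|_{x_2=0}\pmod{\mathcal R^{a+1/4}}. \tag{15}$$

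Test (15) with $\phi=\tilde R^T\psi_\zeta$. In the sense of $\preceq$, this field is bounded in $V$, and $\mathsf e(\phi)=O(h)$ and $\bar\phi'|_{x_2=0}=\zeta+O(h)$. Moreover $\rho[\phi]=h\,\mathsf s[\zeta]$. It follows that $\lambda=O(h^{a+1/4})$. Since $\|\bar\phi'\|_{H^1(0,1)}\lesssim\|\phi\|_V$, the left side of (15) lies in $\mathcal R^{a+1/4}$.

**Step 3: nonlinear errors.** Replace $q$ by $q+\hat q$. Then $F$ changes by $Z=h\tilde\nabla\hat q$. By (8),
$$Z\in\mathcal L^{a+1/2}\cap\mathcal B^{a+1/4},\qquad Ze_1,\ Z-\bar Z\in\mathcal L^{a+1}.$$
Hence $Z^TZ/h\in\mathcal L^{2a-1/4}\subset\mathcal L^{a+1/4}$, and $\sigma$ changes by $\mathbb C\mathsf e(\hat q)+\mathcal L^{a+1/4}$.

The inertial term of $\rho$ changes by $O(h^{a+2})$. The only other new term is $\langle Z\sigma_{\rm new},\tilde\nabla\phi\rangle$. By (12),
$$Z\sigma_{\rm new}=\tfrac{x_3}h\bar ZM+\mathcal L^{a+3/4},$$
so this term lies in $\mathcal R^{a+1/4}$ by (R). We now have $\rho\in\mathcal R^{a+1/4}$, while still $\mathsf s=O(h^a)$.

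**Step 4: correcting the band.** Multiply $\mathsf s$ by a cutoff vanishing near $t_0$, and use Lemma 1 to solve $P'(\tilde y)\mathcal J\zeta=-\mathsf s$ with $\zeta=O(h^a)$. Increase $t_0<0$ so that the cutoff equals 1 on $[t_0,T]$.

Replace $\tilde y$ by $\Xi_{\tilde y}(\zeta)$, and let $\delta A=O(h^a)$ be the change of curvature. Also add $-\nu'\frac{x_3^2}{2h}\operatorname{tr}\delta A\;e_3\in\mathcal V^a$ to $q$. By (1) and (11),
$$\delta F\in\mathcal B^{a+1},\qquad\delta\sigma=\tfrac{x_3}h\mathbb C_2\,\delta A+\mathcal L^{a+1/4}.$$
Modulo $\mathcal R^{a+1/4}$, the change of $\rho$ is therefore
$$\big\langle\tfrac{x_3}h\mathbb C_2\,\delta A,\mathsf e(\phi)\big\rangle+\big\langle\tfrac{x_3}h\mathbb C_2\tilde A,\phi_3\,\delta A\big\rangle.$$
Both terms lie in $\mathcal R^{a+1/4}$: the first by Lemma 5, the second by oddness and (7).

Finally, $P(\tilde y)$ changes by $-\mathsf s+O(h^{2a})$. The factors (9) lie in $\mathcal L^{1/4}$, and their increments lie in $\mathcal L^{a+1/4}$. All other factors in $\mathsf s-P(\tilde y)$ are bounded, with increments $O(h^a)$. So the new slow residual is $O(h^{a+1/4})$. All corrections preserve admissibility. ∎

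## 6. Linear stability, uniformly in $h$

Fix a state of order at least 1. By (11), we have $p:=z-\tilde y\in\mathcal B^1$ and $\nabla z,\nabla^2z,\sigma\in\mathcal B^0$. The second variation of the elastic energy is
$$\mathfrak a(w,\psi)=h^{-2}\langle\mathbb C_h\mathsf e_z(w),\mathsf e_z(\psi)\rangle+h^{-1}\langle\sigma,\nabla w^T\nabla\psi\rangle,$$
where $\mathsf e_z(w)=\operatorname{sym}(\nabla z^T\nabla w)$ and $\mathbb C_h\in\mathbb C+\mathcal B^1$. Define
$$\|w\|_*=h^{-1}\|\mathsf e_z(w)\|+\|w\|,\qquad [w]=\inf_{X\in H^1(S)}\big(h^{-1}\|\nabla w-X\|+\|X\|_{H^1}\big).$$
By (6), the choice $X=\mathsf m\nabla w$ is optimal up to a constant. Lemma 2 gives
$$[w]\lesssim\|w\|_*,\qquad\|\nabla w\|\le\varepsilon\|w\|_*+C_\varepsilon\|w\|. \tag{16}$$

### 6.1 Coercivity

**Lemma 7.** For symmetric fields $\gamma(x_1,x_2)$,
$$h^{-1}\langle\sigma,\gamma\rangle=\int_S\Phi\,\partial_2^2\gamma_{11}+\rho^2[\gamma],\qquad\text{where $\rho^2$ is $O(1)$ in }H^1(0,1)'. \tag{17}$$
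Consequently, with $v=\mathsf mw$,
$$h^{-1}\langle\sigma,\nabla w^T\nabla w\rangle=2\int_S\Phi\big(|\partial_{12}v|^2-\partial_{11}v\cdot\partial_{22}v\big)+O\big([w]^{3/2}\|\nabla w\|^{1/2}+h[w]^2\big). \tag{18}$$
In particular, $h^{-1}|\langle\sigma,\nabla w^T\nabla\psi\rangle|\lesssim[w][\psi]$.

*Proof.* The stress $\sigma^1$ satisfies (17), by its definition and (10). With $\phi=\mathcal P\gamma$, write
$$\langle\sigma-\sigma^1,\gamma\rangle=\langle\sigma-\sigma^1,\gamma-\mathsf e(\phi)\rangle+\langle\sigma,\mathsf e(\phi)\rangle-\langle\sigma^1,\mathsf e(\phi)\rangle.$$
Each term on the right is $O(h)$ in $H^1(0,1)'$.

* In the first, each factor is $O(h^{1/2})$, by Lemmas 3 and 4.
* The second equals $\rho[\phi]-h\langle z_{tt}-f,\tilde R\phi\rangle$, and $\rho\in\mathcal R^1$.
* For the third, use Lemma 3 and $\|\nabla\phi-\overline{\nabla\phi}\|\lesssim h\|\nabla^2\phi\|\preceq h^{1/2}\|\gamma\|_{H^1}$.

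This proves (17).

On the left of (18), replace $\nabla w$ by $X=\mathsf m\nabla w$. Since $\sigma$ is bounded, this costs $O([w]\|\nabla w\|+h[w]^2)$. Now apply (17) to $\gamma=X^TX$. Agmon's inequality in $x_2$ gives
$$|\rho^2[X^TX]|\lesssim\int_{\mathbb T}\|X^TX\|_{H^1(0,1)}\,dx_1\lesssim\|X\|^{1/2}\|X\|_{H^1(S)}^{3/2}.$$
Also $\gamma_{11}=|\partial_1v|^2$. One integration by parts in $x_1$ gives
$$\int_S\Phi\,\partial_2^2|\partial_1v|^2=2\int_S\Phi\big(|\partial_{12}v|^2-\partial_{11}v\cdot\partial_{22}v\big)-2\int_S\partial_1\Phi\;\partial_1v\cdot\partial_{22}v .$$
Since $\partial_1\Phi$ is bounded, (18) follows. The last claim follows by polarization. ∎

**Lemma 8.** Under (4) there are $c,\Lambda>0$, independent of $h$, such that
$$\mathfrak a(w,w)+\Lambda\|w\|^2\ge c\|w\|_*^2.$$

*Proof.* Let $\mathsf e=\mathsf e_z(w)$, $\mathcal Q=h^{-2}\langle\mathbb C\mathsf e,\mathsf e\rangle$ and $B=\mathsf m\,\partial_3\mathsf e''$. After an integration by parts in $\eta_3$, $hB$ is an average of $\mathsf e''$ with weight $12\eta_3\varrho$. Use Cauchy–Schwarz and the inequality $\mathbb C_2\mathsf e'':\mathsf e''\le\mathbb C\mathsf e:\mathsf e$ to get
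$$\int_SD\big(|B|^2+2\nu\det B\big)=\frac1{12}\int_S\mathbb C_2B:B\le(1+O(h))\,\mathcal Q. \tag{19}$$

Apply $\mathsf m$ to the identity
$$\partial_jz\cdot\partial_{\alpha\beta}w=\partial_\alpha\mathsf e_{\beta j}+\partial_\beta\mathsf e_{\alpha j}-\partial_j\mathsf e_{\alpha\beta}-\partial_{\alpha\beta}z\cdot\partial_jw.$$
Since $\nabla^2z$ is bounded, moving $\partial_jz$ outside $\mathsf m$ costs $O(\|\nabla w\|)$. With $Q=\nabla z|_{x_3=0}$, (6) therefore gives
$$\|Q^T\partial_{\alpha\beta}v+B_{\alpha\beta}e_3\|\le C_0\ell^{-1}\mathcal Q^{1/2}+C_\ell\big(\|\nabla w\|+h[w]\big).$$
The matrix $Q$ is orthogonal up to $O(h)$. So (18) yields
$$\mathfrak a(w,w)\ge\Big(1-\frac{C_0}\ell\Big)\mathcal Q-2\int_S\Phi\det B-C_\ell\big(\|w\|_*^{3/2}\|\nabla w\|^{1/2}+h\|w\|_*^2\big).$$

Up to exponentially small errors, the *effective Poisson ratio* $\nu-\Phi/D$ lies between $\nu$ and $\nu-(1+e^{-\pi})(\nu+\theta^2)$. By (4), it stays in a compact subset of $(-1,1)$. Hence $|B|^2+2(\nu-\Phi/D)\det B$ is uniformly positive definite. So, for some $c_0\in(0,1)$ independent of $\ell$,
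$$2\Phi\det B\le(1-c_0)\,D\big(|B|^2+2\nu\det B\big).$$
Insert this and (19), fix $\ell>2C_0/c_0$, and absorb the remaining errors using (16). ∎

### 6.2 A multiplier that follows the rulings

Let $\mathsf D=\partial_t+U\partial_1$ be the time derivative at fixed ruling coordinates $(s,r)$ of $\tilde y$. The function $U$ is smooth, uniformly in $h$.

**Lemma 9.** There are linear operators $\mathcal K(t)$ with $\|\mathcal Kw\|\lesssim\|w\|$ and
$$[\mathcal Kw]+\|\mathcal K_tw\|+h^{-1}\big\|\mathsf e_z(\mathcal Kw)+\operatorname{sym}\big((\nabla\mathsf Dz)^T\nabla w\big)\big\|\lesssim\|w\|_* .$$

*Proof.* We first work on $S$. Let $\mu=\mathsf D\log J^{-2}$ and $\mathcal Ig=\mu g-\int_0^r(\partial_r\mu)g$, so that $\partial_r\mathcal Ig=\mu\,\partial_rg$. Define $\mathcal K_0u$ as the value of $\mathsf Du$ for which the components in (5) satisfy
$$\mathsf D\mathsf u_1=0,\qquad \mathsf D\mathsf u_2=\mathcal I\mathsf u_2,\qquad \mathsf D\mathsf u_3=\mathcal I\mathsf u_3-[\partial_s,\mathcal I]\mathsf u_2 .$$
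The operator $\mathcal K_0$ is built from multiplications and integrations in $r$. So it is bounded on every $H^j(S)$, and its time derivative at fixed $x$ loses at most one derivative.

Let $l_1,l_2,l_3$ be the left sides of (5). With this choice of $\mathsf Du$, we have $\mathsf Dl_1=0$, $\mathsf Dl_2=\mu l_2$ and $\mathsf Dl_3=\mathcal Il_3$. Differentiating the right sides of (5) therefore gives
$$\big\|\epsilon_{\tilde y}(\mathcal K_0u)+\operatorname{sym}\big((\nabla\mathsf D\tilde y)^T\nabla u\big)\big\|\lesssim\|\epsilon_{\tilde y}(u)\|. \tag{20}$$

We now lift $\mathcal K_0$ to $\Omega_h$. Below, $\approx$ means equality up to $O(h\|w\|_*)$ in $L^2$. Let $\omega$ be the skew part of $(\mathsf m\nabla w)Q^{-1}$, and put $u=\mathsf m(w-\omega p)$. Lemma 2, (6) and $p\in\mathcal B^1$ give
$$\nabla w\approx\omega\nabla z,\qquad\nabla u\approx\omega\nabla\tilde y,\qquad\|\omega\|_{H^1}+\|u\|_{H^2}\lesssim\|w\|_*.$$
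Let $Y=\nabla\mathcal K_0u-\omega\nabla\mathsf D\tilde y$. By (20), $\operatorname{sym}(\nabla\tilde y^TY)\approx0$. Let $\hat\omega$ be the skew matrix that minimizes $|\hat\omega\nabla\tilde y-Y|$ at each point. It depends linearly on $Y$, and satisfies $Y\approx\hat\omega\nabla\tilde y$ and $\|\hat\omega\|_{H^1}\lesssim\|w\|_*$. Define
$$\mathcal Kw=\mathcal K_0u+\omega\,\mathsf Dp+\hat\omega\,p.$$
Then
$$\nabla\mathcal Kw\approx\omega\nabla\mathsf Dz+\hat\omega\nabla z .$$
This bounds $[\mathcal Kw]$, because $\nabla z$ and $\nabla\mathsf Dz$ are uniformly Lipschitz. It also gives the strain estimate, because $\omega$ and $\hat\omega$ are skew.

By (6), $\|u\|+h\|\nabla u\|+h\|\omega\|+h\|\hat\omega\|\lesssim\|w\|$. So $\mathcal K$ is bounded on $L^2$. Finally, for fixed $w$, the definitions give $\|\omega_t\|_{H^1}+\|u_t\|_{H^1}+\|\hat\omega_t\|\lesssim\|w\|_*$. This bounds $\mathcal K_tw$. ∎

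**Proposition 10.** Let $\mathcal G=\mathcal K-U\partial_1$. Suppose that $w$ is smooth and $\langle w_{tt},\psi\rangle+\mathfrak a(w,\psi)=\mathfrak r[\psi]$ for all $\psi$. Then, for $t_0\le t_1\le t\le T$ and uniformly in $h$,
$$\big(\|w_t\|^2+\|w\|_*^2\big)(t)\lesssim\big(\|w_t\|^2+\|w\|_*^2\big)(t_1)+\int_{t_1}^t\big|\mathfrak r[w_t-\mathcal Gw]\big| .$$

*Proof.* Let
$$\mathcal H=\tfrac12\|w_t\|^2+\tfrac12\mathfrak a(w,w)-\langle w_t,\mathcal Gw\rangle+\tfrac\Lambda2\|w\|^2.$$
For large $\Lambda$, Lemmas 7–9 and (16) give $\mathcal H\simeq\|w_t\|^2+\|w\|_*^2$. By the equation,
$$\dot{\mathcal H}=\mathfrak r[w_t-\mathcal Gw]+\big\{\tfrac12\mathfrak a_t(w,w)+\mathfrak a(w,\mathcal Gw)\big\}-\langle w_t,\mathcal Gw_t+\mathcal G_tw-\Lambda w\rangle .$$
The last term is $O(\mathcal H)$, since $U\partial_1$ is antisymmetric up to a bounded operator.

The expression $\frac12\mathfrak a_t(w,w)-\mathfrak a(w,U\partial_1w)$ is the time derivative of $\frac12\mathfrak a(w,w)$ when $w$ is transported by $\mathsf Dw=0$. Put $\mathsf U=e_1\otimes\nabla U$, so that $\mathsf D\nabla w=\nabla\mathsf Dw-\nabla w\,\mathsf U$. Up to $O(\|w\|_*^2)$, the term in braces is therefore
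$$h^{-2}\Big\langle\mathbb C_h\mathsf e_z(w),\,\mathsf e_z(\mathcal Kw)+\operatorname{sym}\big((\nabla\mathsf Dz)^T\nabla w\big)\Big\rangle+h^{-1}\langle\sigma,\nabla w^T\nabla\mathcal Kw\rangle+\tfrac1{2h}\langle\check\sigma,\nabla w^T\nabla w\rangle,$$
where $\check\sigma=\sigma_t+\partial_1(U\sigma)-\mathsf U\sigma-\sigma\mathsf U^T\in\mathcal B^0$.

The first two terms are $O(\|w\|_*^2)$ by Lemmas 7 and 9. For the third, note that $\mathsf Ue_1=(\partial_1U)e_1$. Hence $\check\sigma$ satisfies (17) with $\Phi$ replaced by
$$\Phi_t+\partial_1(U\Phi)-2\Phi\,\partial_1U\in\mathcal B^0.$$
The proof of (18) then bounds the third term by $C[w]^2$. Gronwall's inequality finishes the proof. ∎

## 7. Proof of Theorem 2

Take a state $z$ of large order $a$. In this section, exponents written $C$ are independent of $a$.

**Rescaling.** Use the variables $x/h$ and $\tau=t/h^2$, and divide deformations by $h$. This leaves $\nabla z$ unchanged and removes the factor $h^{-2}$ from (2). Sobolev norms of fixed order change by fixed powers of $h$.

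The rescaled domain has uniformly smooth boundary. All derivatives of $\mathbb A=W''(\nabla z)$ are bounded, and $\partial_\tau\mathbb A=O(h^2)$. Korn's inequality on unit cells gives a uniform Gårding inequality for $\mathbb A$ and for all coefficients uniformly close to it. So elliptic estimates for the traction problem are uniform too.

Represent the residual $\mathcal E(z)$ as $\psi\mapsto\int\nabla\varphi:\nabla\psi+\varphi\cdot\psi$. Proposition 6 gives $\|\partial_\tau^j\varphi\|_{H^1}\lesssim h^{a-C}$. Neumann regularity and (11) give $\|\partial_\tau^j\varphi\|_{H^9}\lesssim h^{-C}$. By interpolation,
$$\|\partial_\tau^j\varphi\|_{H^5}\le\varepsilon:=h^{a/2-C}\qquad(j\le4).$$

**The exact solution.** Let $\chi_0(t)$ equal 1 near $t_0$ and 0 for $t\ge0$. We solve
$$\mathcal E(z+w)=\chi_0\,\mathcal E(z),\qquad w=0\text{ near }t_0.$$
The compatibility conditions hold automatically, and $z+w$ solves (2) for $t\ge0$. By the local existence theorem, it suffices to bound
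$$\mathcal X=\sup_\tau\sum_{j\le4}\|w_j\|_{H^{4-j}},\qquad w_j=\partial_\tau^jw.$$
Work on an interval on which $\mathcal X\le h^2$. Let $\mathcal X_0$ be the initial value of $\mathcal X$; here it is zero. Put $\mathcal Y_j=\sup_\tau(\|w_{j+1}\|^2+\|w_j\|_{H^1}^2)$.

The remainder $\mathcal N=W'(\nabla z+\nabla w)-W'(\nabla z)-\mathbb A\nabla w$ satisfies
$$\|\partial_\tau^j\mathcal N\|_{H^{3-j}}\lesssim\mathcal X^2\qquad(j\le3),$$
by the embeddings $H^2\subset L^\infty$ and $H^1\subset L^4$. Proposition 10 therefore gives
$$\mathcal Y_0\lesssim h^{-C}(\mathcal X_0^2+\varepsilon\mathcal X+\mathcal X^3). \tag{21}$$

**Time derivatives.** For $1\le j\le3$, write
$$\partial_\tau^j(\mathbb A\nabla w+\mathcal N)=\mathbb A^w\nabla w_j+H_j,\qquad \mathbb A^w=W''(\nabla z+\nabla w).$$
Then $|\partial_\tau\mathbb A^w|\lesssim h^2$, and
$$\|H_j\|+\|\partial_\tau H_j\|\lesssim h^2\|\nabla w_j\|+\sum_{i<j}\mathcal Y_i^{1/2}+\mathcal X^2.$$
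For large $\Lambda$, consider the energy
$$\tfrac12\|w_{j+1}\|^2+\tfrac12\langle\mathbb A^w\nabla w_j,\nabla w_j\rangle+\langle H_j,\nabla w_j\rangle+\tfrac\Lambda2\|w_j\|^2.$$
Its $\tau$-derivative is
$$\tfrac12\langle\partial_\tau\mathbb A^w\,\nabla w_j,\nabla w_j\rangle+\langle\partial_\tau H_j,\nabla w_j\rangle+\Lambda\langle w_j,w_{j+1}\rangle+O(\varepsilon\mathcal X).$$
By Young's inequality, this is at most
$$Ch^2\big(\|w_{j+1}\|^2+\|w_j\|_{H^1}^2\big)+Ch^{-2}\Big(\sum_{i<j}\mathcal Y_i+\varepsilon\mathcal X+\mathcal X^3\Big).$$
The $\tau$-interval has length $O(h^{-2})$, so the Gronwall factor is bounded. By induction, (21) also holds for $\mathcal Y_1$, $\mathcal Y_2$ and $\mathcal Y_3$.

**Space derivatives.** For $j+l\le2$, elliptic regularity gives
$$\|w_j\|_{H^{l+2}}\lesssim\|w_{j+2}\|_{H^l}+\|w_j\|_{H^1}+\sum_{i<j}\|w_i\|_{H^{l+2}}+\varepsilon+\mathcal X^2.$$
Induction on $l$ and then on $j$ yields $\mathcal X\lesssim\sum_j\mathcal Y_j^{1/2}+\varepsilon+\mathcal X^2$. Altogether, for small $h$,
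$$\mathcal X^2\le h^{-C}\big(\mathcal X_0^2+\varepsilon^2+\mathcal X^3\big). \tag{22}$$

**Conclusion.** The exponent in (22) does not depend on $a$. For large $a$, a continuity argument gives $\mathcal X\le h^{-C}\varepsilon$ on the whole interval of existence. So the solution extends to $t=T$. Increasing $a$ if necessary, $w=O(h^2)$ in $C^2$ in the original variables.

The function $z^h=z+w$ solves (2) on $[0,T]$. The estimates of Theorem 2 follow from $\tilde y-y=O(h^{1/2})$, (11), (12) and the identity $W'(\nabla z)=h\tilde RF\sigma$.

For nearby compatible data, start the same argument at $t=0$. The equation determines the higher initial time derivatives and gives $\mathcal X_0\le h^{-C}(h^{m_0}+\varepsilon)$. For large $m_0$, (22) gives the same conclusions. ∎

## References

[AA] H. Abels, T. Ameismeier, *Large times existence for thin vibrating rods*, arXiv:2109.11618; *Convergence of thin vibrating rods to a linear beam equation*, arXiv:2110.01064.

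[AMM1] H. Abels, M. G. Mora, S. Müller, *The time-dependent von Kármán plate equation as a limit of 3d nonlinear elasticity*, Calc. Var. PDE 41 (2011), 241–259.

[AMM2] H. Abels, M. G. Mora, S. Müller, *Large time existence for thin vibrating plates*, Comm. PDE 36 (2011), 2062–2102.

[BS] D. Buchberger, B. Schmidt, *A derivation of the time dependent von Kármán equations from atomistic models*, arXiv:2411.10233.

[CS] F. Cianci, B. Schmidt, *Dimension reduction for time-dependent von Kármán rods*, arXiv:2510.20623.

[DMWD] M. Deliyianni, K. McHugh, J. T. Webster, E. Dowell, *Dynamic equations of motion for inextensible beams and plates*, arXiv:2107.07454.

[FHMP] L. Freddi, P. Hornung, M. G. Mora, R. Paroni, *A corrected Sadowsky functional for inextensible elastic ribbons*, J. Elasticity 123 (2016).

[FJM1] G. Friesecke, R. D. James, S. Müller, *A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity*, Comm. Pure Appl. Math. 55 (2002).

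[FJM2] G. Friesecke, R. D. James, S. Müller, *A hierarchy of plate models derived from nonlinear elasticity by Gamma-convergence*, Arch. Ration. Mech. Anal. 180 (2006), 183–236.

[FW] Y. C. Fung, W. H. Wittrick, *A boundary layer phenomenon in the large deflexion of thin plates*, Quart. J. Mech. Appl. Math. 8 (1955).

[GH] Y. Grabovsky, D. Harutyunyan, *Exact scaling exponents in Korn and Korn-type inequalities for cylindrical shells*, SIAM J. Math. Anal. 46 (2014).

[H] R. S. Hamilton, *The inverse function theorem of Nash and Moser*, Bull. Amer. Math. Soc. 7 (1982).

[K] H. Koch, *Mixed problems for fully nonlinear hyperbolic equations*, Math. Z. 214 (1993).

[La] H. Lamb, *On the flexure of a flat elastic spring*, Phil. Mag. 31 (1891).

[MM] M. G. Mora, S. Müller, *Convergence of equilibria of three-dimensional thin elastic beams*, Proc. Roy. Soc. Edinburgh A 138 (2008).

[NR] S. Neukamm, K. Richter, *Derivation of a bending model for rods from finite viscoelasticity*, arXiv:2611.04584.

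[QY] Y. Qin, P.-F. Yao, *The time-dependent von Kármán shell equation as a limit of three-dimensional nonlinear elasticity*, arXiv:1802.00593.

[W] W. Wunderlich, *Über ein abwickelbares Möbiusband*, Monatsh. Math. 66 (1962).
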